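# Waveguides and the Sobolev threshold for the nonlinear Maxwell, elastic and compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quasilinear wave equations are locally well-posed in $H^s$ for $s>7/4$ in two dimensions and for $s>2$ in three. We show that this fails for basic physical systems with more than one speed. For the nonlinear Maxwell equations and for isotropic elasticity, local existence fails up to $s=\sqrt{13}/2$ in two dimensions and up to $s=(1+\sqrt{57})/4$ in three. The same construction disproves Q. Wang's conjecture on rough solutions of the three-dimensional compressible Euler equations. In the positive direction, the full charge-free Maxwell–Kerr system on $\mathbb R^3$ is locally well-posed for $s>13/6$.

## 1. Introduction

Let $d\in\{2,3\}$. The Maxwell equations in an isotropic nonlinear medium are
$$\partial_tD=\operatorname{curl}B,\qquad \partial_tB=-\operatorname{curl}E,\qquad E=\psi(|D|^2)D.\tag{M}$$
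Here $\psi$ is smooth and $\psi(0)>0$. If $d=2$, then $B$ is a scalar. If $d=3$, we require $\operatorname{div}B=0$. The charge is $\operatorname{div}D$. The Kerr law $D=(1+|E|^2)E$ has this form, with $\psi'(0)<0$.

### Previous results

We measure regularity at the level of the first-order system. The energy method gives well-posedness for $s>d/2+1$. For quasilinear wave equations with a single light cone, Tataru [16] reached $s>11/6$ for $d=2$ and $s>13/6$ for $d=3$. Smith and Tataru [15] reached $s>s_0$, where
$$s_0=(d+5)/4 .$$
This is sharp, by Lindblad [9] in three dimensions and by [10, 2] in two. Less is known when there are several speeds.

- **Maxwell.** Schippa and Schnaubelt [12] proved well-posedness for $d=2$, $s>11/6$, increasing $\psi$ and zero charge. They predicted $s>13/6$ for $d=3$. Schippa [11] obtained $13/6$ for a simplified model with one light cone, and $9/4$ for a special uniaxial law. For (M) itself on $\mathbb R^3$, I know of no improvement on $s>5/2$.
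- **Elasticity.** An, Chen and Yin [2] proved ill-posedness at $s=s_0$. For a special class of materials in $d=3$, An, Chen and Yu [3] proved well-posedness with the fast part in $H^{2+}$ and the slow part in $H^{3+}$.
- **Euler.** For $d=3$, Wang [17] proved local existence with velocity and density in $H^{2+}$ and vorticity in $H^{2+}$; see also [6]. Andersson and Zhang [1] allowed vorticity in $H^2$. Wang [17, §1.2] conjectured that vorticity in $H^{s-1/2}$ suffices for every $s>2$. For $d=2$, Zhang [18] treated $s>7/4$ with vorticity in $H^{3/2}\cap \dot W^{1,8}$.

To my knowledge, no ill-posedness above $s_0$ was known for Maxwell, for elasticity, or for Euler with vorticity in $H^{s'}$, $s'>d/2$.

### New results

For $s>d/2$, an *$H^s$ solution* is a distributional solution in $L^\infty([0,T];H^s_{\rm loc})$ whose values lie locally in compact subsets of the state space. By the equation and interpolation, such a solution is continuous, and its local $H^s$ bounds hold at every time. We call initial data *$H^s$-bad* if they have no $H^s$ solution for any $T>0$.

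Call a pair $(s,r)$ *admissible* if
$$s_0\le s\le r,\qquad (2s-3)(2r+5-d)<4(d-1).\tag{1.1}$$
The pair $(s,s)$ is admissible exactly when $s_0\le s<s_*$, where
$$s_*=\frac{\sqrt{13}}2\approx1.803\quad(d=2),\qquad s_*=\frac{1+\sqrt{57}}4\approx2.137\quad(d=3).$$
The data in Theorems 1, 3 and 4 can be taken compactly supported and arbitrarily small in the stated norms.

**Theorem 1 (Maxwell, nonexistence).** *Let $\psi'(0)\ne0$.*

*(i) For every admissible $(s,r)$, (M) has $H^s$-bad data $(D_0,B_0)\in H^s$ with $\operatorname{div}D_0\in H^{r-1}$. In particular, (M) is ill-posed in $H^s$ for $s_0\le s<s_*$.*

*(ii) If $d=3$, $\psi'(0)>0$ and $2\le s<s_*$, there are such data with $\operatorname{div}D_0=0$.*

**Theorem 2 (Maxwell, well-posedness).** *Let $d=3$ and $s>13/6$. Assume $\psi(\rho)>0$ and $\psi(\rho)+2\rho\psi'(\rho)>0$ for all $\rho\ge0$, as holds for the Kerr law. For divergence-free $U_0=(D_0,B_0)\in H^s$, (M) has a unique solution $U\in C([0,T];H^s)$ with $\nabla U\in L^2_tL^\infty_x$. The time $T>0$ depends only on a bound for $\|U_0\|_{H^s}$, and $U$ depends continuously on $U_0$.*

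Thus for $\psi'(0)>0$ the threshold for the charge-free system on $\mathbb R^3$ lies between $2.137$ and $2.167$.

**Theorem 3 (Euler).** *Consider the isentropic Euler equations with pressure $p(\rho)$. Assume $p'>0$ and $2p'+\rho p''\ne0$ at $\bar\rho>0$. Let*
$$s\ge s_0,\qquad s'\ge d/2,\qquad (2s-3)(2s'+7-d)<4(d-1).$$
*Then there are $H^s$-bad data with $(\rho_0-\bar\rho,v_0)\in H^s$ and $\operatorname{curl}v_0\in H^{s'}$.*

For $d=3$ the last condition reads $(2s-3)(s'+2)<4$. Taking $s'=s-1/2$ shows that **Wang's conjecture is false for $2<s<\sqrt{17}/2$**. Moreover, for every $s'<2$ existence fails for some $s>2$. So **the vorticity exponent $2$ in [17, 1] is optimal** for a theory covering all $s>2$.

For elasticity, consider $\partial_t^2u=\operatorname{div}W'(\nabla u)$, where $W$ is smooth near $0$ and $W(OPO^T)=W(P)$ for $O\in O(d)$. Assume the linearized pressure and shear speeds satisfy $c_1>c_2>0$. By isotropy there are constants $\alpha_1,\alpha_2$ such that, for unit vectors $\xi$,
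$$W'''(0)(\xi\otimes\xi,\xi\otimes\xi,P)=\alpha_1\operatorname{tr}P+\alpha_2\,\xi\cdot P\xi .$$

**Theorem 4 (elasticity).** *If $\alpha_2(\alpha_1+\alpha_2)\neq0$ and $s_0\le s<s_*$, there are data $(u_0,u_1)\in H^{s+1}\times H^s$ that are $H^s$-bad for the unknown $(\nabla u,\partial_tu)$.*

For example, a St Venant–Kirchhoff material with Lamé constants $\lambda,\mu>0$ has $\alpha_1=\lambda$ and $\alpha_2=2\lambda+6\mu$.

We do not prove that $s_*$ is the exact threshold. Theorem 1(ii) does not cover $\psi'(0)<0$.

### The mechanism

Put $n=d-1$. A beam of wavelength $\lambda^{-1}$, width $\mu^{-1}$ and unit $H^s$ norm has gradient of size $\lambda^{3/2-s}\mu^{n/2}$. For $s>s_0$, any beam narrow enough to make this large diffracts before it can steepen.

A slower wave can change the speed of the beam by $(\mu/\lambda)^2$ in a tube around its path, which is enough to confine it. The cost in $H^r$ is $(\mu/\lambda)^2\mu^{r-n/2}$. Condition (1.1) says that the gradient can be large while this cost is small. We shape the slow wave into a periodic system of lenses that cancels diffraction. The beam then follows Burgers' equation almost up to the shock.

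Harmonic waveguides underlie the linear counterexamples to Strichartz estimates of Smith–Sogge and Smith–Tataru [13, 14], which were adapted to Maxwell in [12]. Here the waveguide must itself solve the nonlinear system. We also use three classical tools: the lens transform for the Schrödinger equation, the correctors of diffractive geometric optics [7], and the Dafermos–DiPerna relative entropy method [5].

## 2. A general theorem

Consider
$$\partial_tU+\sum_j\partial_jF^j(U)=0\tag{2.1}$$
with smooth fluxes. Assume there is a smooth entropy $\mathcal H$, with fluxes $\Psi^j$, such that $D^2\mathcal H>0$ on a closed ball $\mathcal K$ centred at a state $\bar U$. Put $A(\xi)=\sum\xi_jDF^j(\bar U)$.

**(H1) A fast wave.** For some $\xi_0$, the matrix $A(\xi_0)$ has a simple nonzero eigenvalue with eigenvector $e$. Let $\omega(U,\xi)$ be its continuation, and put
$$\ell=D_U\omega(\bar U,\xi_0),\qquad c=\nabla_\xi\omega(\bar U,\xi_0).$$
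We assume that $\ell(e)\ne0$, and that $\partial_\xi^2\omega(\bar U,\xi_0)$ is nonnegative of rank $n$.

**(H2) A coupled slow wave.** On a narrow cone $\mathcal C$ around some $\xi_*\neq0$ there is a smooth real eigenpair $A(\xi)h(\xi)=\omega_\flat(\xi)h(\xi)$, with $h$ homogeneous of degree $0$, such that
$$\ell(h)=1,\qquad \omega_\flat(\xi_*)=c\cdot\xi_*,\qquad(\nabla\omega_\flat(\xi_*)-c)\cdot\xi_0\ne0 .$$

Let $\Gamma=\{\xi\in\mathcal C:\omega_\flat(\xi)=c\cdot\xi\}$ be the Cherenkov cone. A *slow wave* is a function $\operatorname{Re}\int e^{ix\cdot\xi}a(\xi)h(\xi)\,d\xi$ with $a\in C_c^\infty(\mathcal C\cap\{|\xi|>1\})$.

**(H3)** One of the following holds.

- **(a)** $\omega_\flat=0$, and there is a smooth map $\Lambda(X)=X+O(|X|^2)$ such that $\bar U+\Lambda(g)$ is a stationary solution for every uniformly small slow wave $g$.
- **(b)** $\Gamma$ lies in a linear hyperplane $\Sigma$, $h=h_*$ is constant on $\Gamma$, and there is a vector $k$ with
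$$(A(\xi)-c\cdot\xi)k+\tfrac12\sum_j\xi_jD^2F^j(\bar U)(h_*,h_*)=0\qquad(\xi\in\Sigma).$$
- **(c)** $d=3$, and the second fundamental form of $\Gamma$ is nonzero at $\xi_*$. Every nonzero eigenvalue of $A(\xi)$ is $\pm$ the square root of one of finitely many positive definite quadratic forms in $\xi$. Also $\sum\xi_j(F^j(U)-F^j(\bar U))\in\operatorname{Ran}A(\xi)$ for all $U,\xi$.

**Theorem 5.** *Assume (H1)–(H3), and let $(s,r)$ be admissible. In case (b) assume also $2s-3<8n/13$. Let $K\ge1$ and let $\Omega$ be a ball. For large $\lambda$ there are times $0<t_\lambda\to0$, functions $g_\lambda\in H^\infty$, and $f_\lambda=A(\partial)\Phi_\lambda$ with $\Phi_\lambda\in C_c^\infty(\Omega)$, such that*
$$\|g_\lambda\|_{H^r}\to0,\qquad\|f_\lambda\|_{H^s}\le1/K,\qquad\|f_\lambda\|_{L^2}=O(\lambda^{-s}),$$
*and the following holds. Suppose that, along a sequence $\lambda\to\infty$, $U_\lambda$ is an $H^s$ solution on $[0,t_\lambda]\times\Omega$ with values in $\mathcal K$ and*
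$$\|U_\lambda(0)-\bar U-g_\lambda-f_\lambda\|_{L^2(\Omega)}=o(\lambda^{-s}).\tag{2.2}$$
*Then $\liminf\|U_\lambda(t_\lambda)\|_{H^s(\Omega)}\ge K$. In cases (b) and (c), $g_\lambda$ is a slow wave.*

### Normalization

The following conventions hold through Section 5. Centre $\Omega$ at $0$, and arrange $\bar U=0$, $F^j(0)=0$ and $D^2\mathcal H(0)=I$. Choose linear coordinates $x=(y,z)\in\mathbb R^n\times\mathbb R$, with dual variables $\xi=(\eta,\zeta)$, such that $\xi_0=(0,1)$ and $\partial_\eta^2\omega(0,\xi_0)=I$. Pass to the frame moving with velocity $c$, which replaces $F^j(U)$ by $F^j(U)-c_jU$.

These changes alter norms by fixed factors and may require shrinking $\Omega$. This is harmless, since $K$ is arbitrary and $t_\lambda\to0$.

In the new frame put $A^j=DF^j(0)$ and $Q^j=D^2F^j(0)$. The matrices $A^j$ are symmetric, and $\ker A^d=\mathbb Re$, where we take $|e|=1$. Let $J$ be the inverse of $A^d$ on $e^\perp$, with $Je=0$. Then $\Pi=A^dJ$ is the orthogonal projection onto $e^\perp$. First- and second-order perturbation theory give
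$$\langle e,A^je\rangle=0,\qquad\ell(X)=\langle e,Q^d(X,e)\rangle,\qquad-\sum_{j,k\le n}\langle A^je,JA^ke\rangle\eta_j\eta_k=\tfrac12|\eta|^2.\tag{2.3}$$
Put $\gamma=\ell(e)\neq0$.

By (1.1) we can fix $m$ with
$$\frac12\le\frac{2s-3}{n}<m<\frac{2}{r+2-n/2}\le\frac23,\tag{2.4}$$
and with $m<8/13$ in case (b). Define
$$\mu=\lambda^m,\qquad\varepsilon=\mu/\lambda,\qquad\kappa=\mu^2/\lambda,\qquad a=\lambda^{-s}(\lambda\mu^n)^{1/2},\qquad b=a\lambda .$$
Then (2.4) and $s\ge s_0$ imply
$$b\to\infty,\qquad b/\kappa\to0,\qquad\varepsilon\kappa=\mu\varepsilon^2\to0,\qquad\mu a=\varepsilon b\to0.\tag{2.5}$$
We write $(Y,Z)=(\mu y,\lambda z)$. For any profile $\varphi$,
$$\|a\varphi(\mu y,\lambda z)\|_{L^2}=\lambda^{-s}\|\varphi\|_{L^2},\qquad\|a\varphi(\mu y,\lambda z)\|_{H^s}\le\|\varphi\|_{H^s}.\tag{2.6}$$

**Lemma 6 (relative entropy).** *Let $U$ be an $H^s$ solution and let $V\in C^1$, both with values in $\mathcal K$. Put $\mathcal R=\partial_tV+\sum\partial_jF^j(V)$. If $t$ is small in terms of $\Omega$ and the system, then*
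$$\|(U-V)(t)\|_{L^2(\Omega/2)}\le C_0e^{C_0\int_0^t\|\nabla V\|_\infty}\Big(\|(U-V)(0)\|_{L^2(\Omega)}+\int_0^t\|\mathcal R\|_{2}\Big).$$
*The constant $C_0$ depends only on the system and $\mathcal K$.*

*Proof.* The solution $U$ is bounded and locally $H^1$ in space-time, so it satisfies the entropy equality. Put
$$\mathcal H(U|V)=\mathcal H(U)-\mathcal H(V)-D\mathcal H(V)(U-V),$$
$$\Psi^j(U|V)=\Psi^j(U)-\Psi^j(V)-D\mathcal H(V)(F^j(U)-F^j(V)).$$
The chain rule shows that $\partial_t\mathcal H(U|V)+\sum\partial_j\Psi^j(U|V)$ equals
$$-\sum_jD^2\mathcal H(V)\big(\partial_jV,\;F^j(U)-F^j(V)-DF^j(V)(U-V)\big)-D^2\mathcal H(V)(\mathcal R,U-V).$$
Also $|\Psi^j(U|V)|\lesssim\mathcal H(U|V)\simeq|U-V|^2$. Integrate over a truncated backward cone and apply Gronwall's inequality. ∎

## 3. Lenses that cancel diffraction

**Lemma 7.** *Let $w$ be a smooth, compactly supported solution of*
$$\partial_\tau w+\gamma w\partial_Zw=0\quad\text{on }[0,\tau_*]\times\mathbb R^d,$$
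*and put $M=1+\sup|\partial_Zw|$. For every $\vartheta>0$ there are $P>0$ and smooth real functions $q(\theta)$ and $u(\theta,\tau,Y,Z)$, both $P$-periodic in $\theta$, with the following properties. The function $u$ is smooth in $(\theta,\tau)$ with values in the Schwartz space, and its $Z$-frequencies lie in a fixed compact subset of $\mathbb R\setminus\{0\}$. Moreover,*
$$\partial_\theta u+\tfrac12\partial_Z^{-1}\Delta_Yu+\tfrac12q(\theta)|Y|^2\partial_Zu=0,\tag{3.1}$$
$$\sup_\tau\|u(0,\tau)-w(\tau)\|_2\le\vartheta,\tag{3.2}$$
$$\frac1P\int_0^P\sup_\tau\|\partial_\tau u+\gamma u\partial_Zu\|_2\,d\theta\le\vartheta,\qquad\frac1P\int_0^P\sup_\tau\|\partial_Zu\|_\infty\,d\theta\le M.\tag{3.3}$$

It is essential that $M$ does not depend on $\vartheta$.

*Proof.* Let $\tilde w=\chi(D_Z)w$, where $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$ is even and $0\le\chi\le1$. As $\chi$ increases to $1$, we have $\tilde w\to w$ in $C^1([0,\tau_*];H^4)$. Fix $\chi$ so that, for all $\tau$,
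$$\|\tilde w-w\|_2\le\vartheta,\qquad\|\partial_\tau\tilde w+\gamma\tilde w\partial_Z\tilde w\|_2\le\vartheta/2,\qquad\|\partial_Z\tilde w\|_\infty\le M-\tfrac12 .$$

Let $S(\phi)$ be the solution group of (3.1) with $q\equiv1$. After a Fourier transform in $Z$ and a dilation of $Y$ by $|\zeta|^{1/2}$, it becomes
$$\exp\big(-\tfrac i2\phi\operatorname{sgn}(\zeta)(-\Delta+|Y|^2)\big).$$
Hence it acts smoothly on real Schwartz functions with the given frequency support. The spectrum of $\frac12(-\Delta+|Y|^2)$ is $\frac n2+\mathbb N_0$, so $S(4\pi)=I$.

For small $\alpha>0$ put $P=\alpha+\alpha^4$. Choose a smooth, positive, $P$-periodic function $R$ with
$$R=1\text{ on }[0,\alpha],\qquad\int_0^PR^{-2}\,d\theta=4\pi .$$
Put $\phi(\theta)=\int_0^\theta R^{-2}$ and $q=R^{-4}-R''/R$. Define
$$u(\theta,\tau,Y,Z)=R^{-n/2}\,\big[S(\phi(\theta))\tilde w(\tau)\big]\Big(\frac YR,\;Z+\frac{R'}{2R}|Y|^2\Big).$$
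This function is $P$-periodic, and $u(0,\tau)=\tilde w(\tau)$, which gives (3.2). Write $v=S(\phi)\tilde w$. Direct differentiation shows that $\partial_Z$ of the left side of (3.1) is
$$R^{-n/2}\Big(R^{-2}v_{\phi Z}+\tfrac12R^{-2}\Delta_Y v+\tfrac12(R''/R+q)|Y|^2v_{ZZ}\Big),$$
with the derivatives of $v$ evaluated at the transformed point. This vanishes by the choice of $q$, so (3.1) holds.

For $\theta\in[0,\alpha]$ we have $u=\tilde w+O(\alpha)$ in $C^1_\tau H^4$. For $\theta\in[\alpha,P]$ we have, uniformly in $\alpha$,
$$\|u\|_2+\|\partial_\tau u\|_2\lesssim1,\qquad\|\partial_Zu\|_\infty\lesssim R^{-n/2}\le1+R^{-1}.$$
Cauchy–Schwarz gives $\int_\alpha^PR^{-1}\le\sqrt{4\pi}\,\alpha^2$. So $[\alpha,P]$ contributes $O(\alpha)$ to both averages in (3.3). Taking $\alpha$ small finishes the proof. ∎

## 4. Realizing the lenses by an exact solution

**Proposition 8.** *Let $q$ be smooth and periodic. There are an integer $N$ and, for large $\lambda$, smooth solutions $G=G_\lambda$ of (2.1) on $[0,1]\times\mathbb R^d$ such that*
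$$\mu\|G\|_\infty+\|\nabla_{t,x}G\|_\infty+\|G(0)\|_{H^r}\to0,\tag{4.1}$$
$$\lambda\int_0^1\sup_x\,\langle(Y,Z)\rangle^{-N}\big|\ell(G)-\tfrac12\kappa^2q(\kappa t)|y|^2\big|\,dt\to0.\tag{4.2}$$
*In cases (b) and (c), $G(0)$ is a slow wave.*

*Proof.* Put $L=\lambda^{\epsilon_1}$, $\nu=\mu/L$ and $\delta=\kappa^2/\nu^2=\varepsilon^2L^2$. By (2.4), for small $\epsilon_1>0$ the quantities
$$\kappa L/\nu,\qquad\mu\delta,\qquad\delta\nu^{r-n/2},\qquad\lambda\delta^2\nu^{1/2}\tag{4.3}$$
are negative powers of $\lambda$. In case (b) so is $\lambda\delta^2\kappa L\nu^{1/2}$, whose exponent is $\frac{13}2m-4+O(\epsilon_1)$. Fix such an $\epsilon_1$ and an integer $N\ge\max(3,1/\epsilon_1)$.

**Step 1: a linear solution.** The slow eigenvalue in the moving frame is $\tilde\omega=\omega_\flat-c\cdot\xi$. At $\xi_*=(\eta_*,\zeta_*)$ we have $\tilde\omega=0$ and $\partial_\zeta\tilde\omega\ne0$. Euler's identity therefore gives $\eta_*\ne0$. Solve $\tilde\omega(\xi)=\sigma$ by
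$$\xi(\sigma,\eta)=(\eta,\zeta(\sigma,\eta)).$$
This function is smooth and homogeneous of degree one on a cone around $(0,\eta_*)$.

Choose $p(y)=\int e^{iy\cdot\eta}\hat p(\eta)\,d\eta$, with $\hat p$ smooth and supported in a small ball around $\eta_*$, such that
$$p(y)=\tfrac12|y|^2+O(|y|^N).$$
This prescribes finitely many moments of $\hat p$. It is possible because monomials are linearly independent on any ball.

Multiply $q(\kappa t)$ by a fixed cutoff equal to $1$ on $[0,1]$, and truncate smoothly to frequencies $|\sigma|\lesssim\kappa L$. This gives a real function $\tilde q(t)=\int e^{-it\sigma}\hat q(\sigma)\,d\sigma$. Since the Fourier coefficients of $q$ decay rapidly,
$$\|\hat q\|_1+\|\hat q\|_2\lesssim1,\qquad|\tilde q(t)-q(\kappa t)|\lesssim L^{-N}\quad(0\le t\le1).$$

Define
$$G_1=\delta\operatorname{Re}\iint e^{i(x\cdot\xi(\sigma,\nu\eta)-t\sigma)}\,h(\xi(\sigma,\nu\eta))\,\hat q(\sigma)\hat p(\eta)\,d\sigma\,d\eta .$$
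It solves $\partial_tG_1+\sum A^j\partial_jG_1=0$. At each time it is a slow wave with frequencies $|\xi|\simeq\nu$. The triangle inequality and Plancherel's theorem give
$$\|\partial^\alpha_{t,x}G_1\|_\infty\lesssim\delta\nu^{|\alpha|},\qquad\|G_1(t)\|_2\lesssim\delta\nu^{-n/2}.\tag{4.4}$$
So $G_1$ satisfies (4.1).

At $z=0$ we have $\ell(G_1)=\delta\tilde q(t)\operatorname{Re}p(\nu y)$. Hence
$$\lambda\big|\ell(G_1)-\tfrac12\kappa^2q(\kappa t)|y|^2\big|\lesssim\lambda\delta L^{-N}(1+|Y|^N)+\delta\nu|Z|,$$
and $G_1$ also satisfies (4.2). It remains to find an exact solution satisfying (4.1) and
$$\lambda\|G-G_1\|_{L^1_tL^\infty_x}\to0.\tag{4.5}$$

**Step 2: case (a).** Take $G=\Lambda(G_1)$. Then $G-G_1=O(\delta^2)$, which gives (4.5). The chain rule and Moser's estimate give (4.1).

**Step 3: a stability estimate.** Put $\|f\|_*=\sum_{|\alpha|\le4}\nu^{-|\alpha|}\|\partial^\alpha f\|_2$. Then
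$$\|f\|_\infty+\nu^{-1}\|\nabla f\|_\infty\lesssim\nu^{d/2}\|f\|_* .$$
Suppose $G_0$ satisfies (4.4). Suppose also that its residual $\mathcal R_0$ in (2.1) and its initial value obey
$$\sup_t\|\mathcal R_0\|_*+\|G_0(0)-G_1(0)\|_*\lesssim\varrho,\qquad\text{where }\nu^{d/2}\varrho=o(\delta).$$
Let $G$ be the classical solution with data $G_1(0)$. The difference $X=G-G_0$ satisfies
$$\partial_tX+\sum DF^j(G)\partial_jX=-\sum\big(DF^j(G)-DF^j(G_0)\big)\partial_jG_0-\mathcal R_0 .$$
As long as $\nu^{d/2}\|X\|_*\le\delta$, the usual $H^4$ energy estimate, with symmetrizer $D^2\mathcal H(G)$ and in variables rescaled by $\nu$, gives
$$\|X(t)\|_*\lesssim\varrho+\delta\nu\int_0^t\|X\|_* .$$
Since $\delta\nu\to0$, the bootstrap closes. Thus $G$ exists on $[0,1]$, satisfies (4.1), and
$$\sup_t\|G-G_0\|_*\lesssim\varrho .\tag{4.6}$$

**Step 4: case (b).** Put $\ell_1=\ell(G_1)$ and $G_0=G_1+\ell_1^2k$. The space-time frequencies of $\ell_1$ and $\ell_1^2$ satisfy
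$$|\sigma|+\operatorname{dist}(\xi,\Sigma)\lesssim\kappa L .$$
In the integral defining $G_1$ we have $h-h_*=O(\kappa L/\nu)$. Hence
$$\|G_1-\ell_1h_*\|_*\lesssim(\kappa L/\nu)\,\delta\nu^{-n/2}.$$
By Taylor expansion, the residual of $G_0$ is
$$\partial_t(\ell_1^2)k+\sum_j\partial_j(\ell_1^2)\big(A^jk+\tfrac12Q^j(h_*,h_*)\big)$$
plus terms with $\|\cdot\|_*$ norm $O((\kappa L+\delta\nu)\delta^2\nu^{-n/2})$.

By (H3b), the symbol of the displayed sum vanishes on $\Sigma$. It is therefore $O(\kappa L)$ on the spectrum of $\ell_1^2$. So we may take $\varrho=\kappa L\delta^2\nu^{-n/2}$. Then
$$\lambda\nu^{d/2}\varrho=\lambda\delta^2\kappa L\nu^{1/2}\to0.$$
Since $\lambda\delta\ge1$, Step 3 applies. Now (4.6) and $G_0-G_1=O(\delta^2)$ give (4.5).

**Step 5: case (c).** Here $n=2$. For fixed $\sigma$, the $\eta$-integral in $G_1$ is
$$I_\sigma(y,z)=\int e^{i\nu(y\cdot\eta+z\zeta(\sigma/\nu,\eta))}\,h(\xi(\sigma/\nu,\eta))\,\hat p(\eta)\,d\eta .$$
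By the curvature assumption, some second directional derivative of $\zeta(\sigma/\nu,\cdot)$ is bounded away from zero on the support of $\hat p$. Van der Corput's lemma and Plancherel's theorem give
$$\|I_\sigma(\cdot,z)\|_\infty\lesssim\langle\nu z\rangle^{-1/2},\qquad\|I_\sigma(\cdot,z)\|_{L^2_y}\lesssim\nu^{-1}.$$
The same bounds hold for $G_1/\delta$, because $\|\hat q\|_1\lesssim1$. Using (4.4) on $|z|\ge1$, we obtain
$$\|G_1(t)\|_4^4\lesssim\delta^4\nu^{-2}\int_{|z|\le1}\langle\nu z\rangle^{-1}dz+\delta^2\nu^{-1}\|G_1(t)\|_2^2\lesssim\delta^4\nu^{-3}\log\nu .$$

Put $\mathcal N^j(X)=F^j(X)-A^jX$ and $\varrho=\delta^2\nu^{-1/2}(\log\nu)^{1/2}$. The chain rule and Bernstein's inequality give
$$\|\mathcal N^j(G_1)\|_*\lesssim\|G_1\|_4^2\lesssim\varrho/\nu .$$
By (4.3), $\nu^{3/2}\varrho=o(\delta)$. So Step 3 applies with $G_0=G_1$, and consequently
$$\|\mathcal N^j(G)\|_*\lesssim\varrho/\nu+\delta\varrho\lesssim\varrho/\nu.$$

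The difference $G-G_1$ has zero data and solves the constant-coefficient system with source $-\sum\partial_j\mathcal N^j(G)$. By (H3c), the Fourier transform of the source lies in the range of the original matrix $A(\xi)$. On that range the propagator is a finite sum of half-wave propagators, composed with translations and orthogonal Fourier projections. The standard Strichartz estimate $H^{1+\epsilon}(\mathbb R^3)\to L^2([0,1];L^\infty)$ gives
$$\|G-G_1\|_{L^1L^\infty}\lesssim_\epsilon\nu^{1+\epsilon}\varrho .$$
For small $\epsilon$, the last entry of (4.3) yields (4.5). ∎

## 5. Proof of Theorem 5

**Step 1: the profile and the data.** Let $w$ solve Burgers' equation with $w(0)=\chi(Y)W'(Z)$. Here $\chi,W\in C_c^\infty$, $0\le\chi\le1$, $\chi=1$ on the unit ball, and $W\neq0$. Take $W$ so small that $\|w(0)\|_{H^s}\le1/(2K)$.

The solution is smooth and compactly supported up to a finite maximal time. For $|Y|\le1$ it does not depend on $Y$, its $L^2_Z$ norm is conserved, and $\sup_Z|\partial_Zw|$ tends to infinity at that time. Since $s>3/2$, Sobolev embedding in $Z$ gives
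$$\||D_Z|^sw(\tau)\|_{L^2(\mathbb R^d)}\to\infty .$$
By duality we can fix $\tau_*$ before the maximal time and $\varphi\in C_c^\infty(\mathbb R^d)$ with
$$\||D_Z|^{3-s}\varphi\|_2=1,\qquad\int w(\tau_*)\,\partial_Z^3\varphi\ge K+1.\tag{5.1}$$

Fix $\vartheta>0$, to be chosen in terms of $w$ and $\varphi$ only. Take $q,u,P$ from Lemma 7, and then $G$ from Proposition 8. Set
$$g_\lambda=G(0),\qquad\Phi_\lambda=\frac{a}{\lambda c_d}\chi(\mu y)W(\lambda z)e .$$
Here $c_d=c\cdot\xi_0$ is the nonzero eigenvalue in (H1). The original operator $A(\partial)$ is $\sum(A^j+c_j)\partial_j$. Hence
$$f_\lambda=a\,(w(0)e+\varepsilon w_1)(\mu y,\lambda z)$$
for a fixed $w_1\in C_c^\infty$, and (2.6) gives the stated bounds on $f_\lambda$.

Let $t_\lambda$ be the largest multiple of $P/\kappa$ not exceeding $\tau_*/b$. By (2.5), $t_\lambda\to0$ and $bt_\lambda\to\tau_*$.

**Step 2: an approximate solution.** Evaluate $u$ at $(\theta,\tau,Y,Z)=(\kappa t,bt,\mu y,\lambda z)$. Define
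$$V=G+av,\qquad v=ue+\varepsilon u_1+u_2,$$
where
$$u_1=-\sum_{j\le n}JA^je\;\partial_Z^{-1}\partial_{Y_j}u,$$
$$u_2=-J\Big(\varepsilon^2\sum_{j\le n}A^j\partial_Z^{-1}\partial_{Y_j}u_1+Q^d(G,e)u+\tfrac a2Q^d(e,e)u^2\Big).$$

Write $\mathbf o$ for any function that, multiplied by any fixed power of $\langle(Y,Z)\rangle$, tends to zero uniformly on $[0,t_\lambda]\times\mathbb R^d$. By (2.5) and (4.1), each of $\mu u_2$, $\partial_tu_2$ and $\nabla_yu_2$ is $\mathbf o$. Also
$$\partial_zu_2=-J\mathcal B+\mathbf o,$$
where
$$\mathcal B=\kappa\sum_{j\le n}A^j\partial_{Y_j}u_1+\lambda Q^d(G,e)\partial_Zu+b\,Q^d(e,e)u\partial_Zu .$$
Since $\lambda\le\mu^2$, we have $\mu^{-1}\partial_zu_2=\mathbf o$. Taylor expansion gives, uniformly,
$$DF^j(V)=A^j+o(\mu^{-1}),\qquad DF^d(V)=A^d+Q^d(G+aue,\cdot)+o(\lambda^{-1}).$$

Because $G$ is an exact solution and $\nabla G\to0$ uniformly, the residual of $V$ satisfies
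$$\mathcal R/a=\partial_tv+\sum_jDF^j(V)\partial_jv+\mathbf o .$$
Its terms are
$$\begin{aligned}
\partial_tv&=(\kappa\partial_\theta u+b\partial_\tau u)e+\mathbf o,\\
DF^j(V)\partial_{y_j}v&=\mu A^je\,\partial_{Y_j}u+\kappa A^j\partial_{Y_j}u_1+\mathbf o\qquad(j\le n),\\
DF^d(V)\partial_zv&=\mu A^d\partial_Zu_1-\Pi\mathcal B+\lambda Q^d(G,e)\partial_Zu+b\,Q^d(e,e)u\partial_Zu+\mathbf o .
\end{aligned}$$
The terms with the factor $\mu$ cancel, since $A^je\perp e$. What remains is
$$\mathcal R/a=\big(\kappa\partial_\theta u+b\partial_\tau u+\langle e,\mathcal B\rangle\big)e+\mathbf o .$$
By (2.3),
$$\langle e,\mathcal B\rangle=\tfrac\kappa2\partial_Z^{-1}\Delta_Yu+\lambda\ell(G)\partial_Zu+b\gamma u\partial_Zu .$$
Using (3.1) and $\kappa|Y|^2=\lambda\kappa^2|y|^2$, we conclude that
$$\mathcal R/a=\Big[b(\partial_\tau u+\gamma u\partial_Zu)+\lambda\big(\ell(G)-\tfrac12\kappa^2q(\kappa t)|y|^2\big)\partial_Zu\Big]e+\mathbf o .$$
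Moreover, $\|\nabla V\|_\infty\le b\|\partial_Zu\|_\infty+o(1)$.

The interval $[0,t_\lambda]$ consists of whole periods in $\theta$. Thus (2.6), (3.3) and (4.2) give
$$\int_0^{t_\lambda}\|\mathcal R\|_2\,dt\le(\tau_*\vartheta+o(1))\lambda^{-s},\qquad\int_0^{t_\lambda}\|\nabla V\|_\infty\,dt\le\tau_*M+o(1).$$

**Step 3: growth of the true solution.** By (2.2) and (3.2),
$$\|U_\lambda(0)-V(0)\|_{L^2(\Omega)}\le(\vartheta+o(1))\lambda^{-s}.$$
Apply Lemma 6, and use (3.2) again at time $t_\lambda$, where $\theta\in P\mathbb Z$. We obtain
$$\limsup\lambda^s\big\|U_\lambda(t_\lambda)-G(t_\lambda)-a\,w(\tau_*,\mu y,\lambda z)e\big\|_{L^2(\Omega/2)}\le C_w\vartheta.\tag{5.2}$$
The constant $C_w=1+C_0(1+\tau_*)e^{C_0\tau_*M}$ is independent of $\vartheta$.

Test against
$$\varphi_\lambda=\lambda^s(\lambda\mu^n)^{1/2}(\partial_Z^3\varphi)(\mu y,\lambda z)\,e .$$
For large $\lambda$ this is supported in $\Omega/2$, and
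$$\|\varphi_\lambda\|_{H^{-s}}\le\||D_z|^{-s}\varphi_\lambda\|_2=1,\qquad\|\varphi_\lambda\|_2=\lambda^s\|\partial_Z^3\varphi\|_2 .$$
Its pairing with $a\,w(\tau_*)e$ is at least $K+1$, by (5.1). One integration by parts shows that its pairing with $G(t_\lambda)$ is $O(\|\nabla G\|_\infty/b)=o(1)$, and that it annihilates constants. Hence (5.2) gives
$$\liminf\|U_\lambda(t_\lambda)\|_{H^s(\Omega)}\ge K+1-C_w\vartheta\|\partial_Z^3\varphi\|_2 .$$
This is at least $K$ if $\vartheta$ was chosen small enough. ∎

## 6. Proofs of Theorems 1, 3 and 4

We return to the original variables. Let $e_1,\dots,e_d$ be the coordinate vectors, and let $P_\xi$ be the orthogonal projection onto $\xi^\perp$. In all cases $\xi_0=e_d$.

### 6.1. Gluing

Let $\chi\in C_c^\infty(2\Omega)$ equal $1$ on $\Omega$. In each application we choose data that satisfy (2.2) and equal $\bar U$ outside $2\Omega$. The basic choice is
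$$\bar U+\chi g_\lambda+f_\lambda.\tag{6.1}$$
If $\omega_\flat(\xi_*)\ne0$, we may shrink $\mathcal C$ and divide the Fourier amplitude of $g_\lambda$ by $i\omega_\flat$. This gives $g_\lambda=A(\partial)\Phi'_\lambda$ with $\Phi_\lambda'\to0$ in $H^{r+1}$. We can then use
$$\bar U+A(\partial)(\chi\Phi'_\lambda+\Phi_\lambda).\tag{6.2}$$

By Theorem 5, for all large $\lambda$, every $\mathcal K$-valued $H^s$ solution on $[0,t_\lambda]\times\Omega$ with the chosen data has $\|U(t_\lambda)\|_{H^s(\Omega)}\ge K-1$.

Take disjoint balls $2\Omega_j$ inside the unit ball, and put $K_j=2^jK_0$ with $K_0$ large. Choose $\lambda_j$ so large that the preceding statement holds, that $t_{\lambda_j}\le2^{-j}$, and that the cut-off version of $g_{\lambda_j}$ has $H^r$ norm at most $1/K_j$. The sum of the perturbations converges in $H^s$ and has norm $O(1/K_0)$.

Suppose the resulting data had an $H^s$ solution $U$. By continuity, $U$ would take values in $\mathcal K$ on the unit ball for a short time. Then
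$$\|U(t_{\lambda_j})\|_{H^s(\Omega_j)}\ge K_j-1$$
for all large $j$, a contradiction. So the data are $H^s$-bad, whatever their values outside the closed unit ball.

It remains to check (H1)–(H3) and the constraints. In each example $\omega(\bar U,\cdot)$ is the square root of a positive definite quadratic form, so the Hessian condition in (H1) holds.

### 6.2. Maxwell

The energy $\frac12|B|^2+\frac12\int_0^{|D|^2}\psi$ is an entropy with Hessian $\operatorname{diag}(\mathsf K(D),I)$, where
$$\mathsf K(D)=\psi I+2\psi'D\otimes D .$$
This is positive definite for small $D$.

If an eigenvector has eigenvalue $\omega\neq0$, its $D$-component $X\in\xi^\perp$ solves $\omega^2X=|\xi|^2P_\xi\mathsf KX$. This gives the extraordinary wave and, for $d=3$, the ordinary wave:
$$\omega^2=|\xi|^2(\psi+2\psi'|P_\xi D|^2),\quad X=P_\xi D;\qquad\qquad\omega^2=\psi|\xi|^2,\quad X=D\times\xi.$$

Take $\bar U=(\bar D,0)$ with $\bar D$ small and $D_\perp=P_{\xi_0}\bar D\ne0$. Let $\omega$ be the positive extraordinary eigenvalue, which is simple. On a vector with $D$-component $X$,
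$$2\omega\,\ell=(2\psi'+4\psi''|D_\perp|^2)\,\bar D\cdot X+4\psi'D_\perp\cdot X.\tag{6.3}$$
For $X=D_\perp$ this is $(6\psi'+4\psi''|D_\perp|^2)|D_\perp|^2\ne0$. So (H1) holds.

*Part (i).* Take $\bar D=\alpha e_1$ with $\alpha>0$ small. Then $c$ is a nonzero multiple of $e_d$. Let $\omega_\flat=0$ and $\xi_*=e_1$, and let $h(\xi)$ be proportional to $(\mathsf K(\bar D)^{-1}\xi,0)$. By (6.3), $h$ can be normalized so that (H2) holds.

Any curl-free $E$ with $B=0$ is stationary. So (H3a) holds with
$$\Lambda(X,X')=\big(E^{-1}(E(\bar D)+\mathsf K(\bar D)X)-\bar D,\;X'\big).$$
Use the data (6.1). The field $f_\lambda$ consists of curls, and $g_\lambda$ has no $B$-component. Thus the constraint on $B$ holds. The charge comes only from $\chi g_\lambda$, so it lies in $H^{r-1}$ after summation.

*Part (ii).* Take $r=s$, $\bar D=\alpha(1,0,1)$ and $\omega_\flat=\sqrt\psi\,|\xi|$. Since $\psi'>0$,
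$$|c|\ge c\cdot\xi_0=\omega>\sqrt\psi=|\nabla\omega_\flat| .$$
So $\{\omega_\flat=c\cdot\xi\}$ is a nondegenerate circular cone, and the transversality condition in (H2) holds on it. Choose $\xi_*$ on this cone with nonzero second component. For $X=\bar D\times\xi$, (6.3) equals $-4\psi'\alpha^2\xi_2$, which is nonzero near $\xi_*$. This proves (H2).

Since $\operatorname{Ran}A(\xi)=\xi^\perp\times\xi^\perp$, (H3c) holds. The data (6.2) are divergence-free.

In both parts, finally replace the constant $\bar D$ by a smooth, compactly supported, divergence-free field of size $O(\alpha)$ that equals $\bar D$ on the ball of radius $2$. ∎

### 6.3. Euler

Use $U=(\rho,\rho v)$ and $\bar U=(\bar\rho,0)$, with the physical energy as entropy. Let
$$\omega=v\cdot\xi+c_s(\rho)|\xi|,\qquad c_s=\sqrt{p'} .$$
Then $c=c_se_d$ and $e=(1,c_se_d)$. We have $\ell(e)=c_s'+c_s/\bar\rho\ne0$, which is (H1).

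Take $\omega_\flat=0$, $\xi_*=e_1$, and the vorticity mode
$$h(\eta,\zeta)=\big(0,\;\bar\rho\,(-\zeta\eta/|\eta|^2,\,1)\big).$$
Then (H2) holds, with $\Gamma\subset\Sigma=\{\zeta=0\}$ and $h_*=(0,\bar\rho e_d)$. For $\xi\in\Sigma$, the flux $\sum\xi_jF^j$ is constant on the line $\bar U+\mathbb Rh_*$. So (H3b) holds with $k=0$.

Put $r=s'+1$. The hypotheses give $2s-3<4n/7<8n/13$. In particular $s\le r$, and Theorem 5 applies.

Write $g_\lambda=(0,g')$ and $f_\lambda=(f^0,f')$. Since $f_\lambda=A(\partial)\Phi_\lambda$, the field $f'$ is a gradient. Choose
$$\rho_0=\bar\rho+f^0,\qquad v_0=(\chi g'+f')/\bar\rho .$$
In conservative variables these data differ from (6.1) by $(0,f^0v_0)$. By interpolation $\|v_0\|_\infty\to0$. So this difference is $o(\lambda^{-s})$ in $L^2$, and (2.2) holds. Finally,
$$\operatorname{curl}v_0=\operatorname{curl}(\chi g')/\bar\rho\to0\quad\text{in }H^{s'} .$$
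The gluing argument completes the proof. ∎

### 6.4. Elasticity

Add to $W$ multiples of the null Lagrangians $\operatorname{tr}P$ and $(\operatorname{tr}P)^2-\operatorname{tr}(P^2)$. This changes neither the equation nor $W'''$. We may thus assume
$$W(P)=\tfrac12c_2^2|P|^2+\tfrac12(c_1^2-c_2^2)(\operatorname{tr}P)^2+O(|P|^3).$$
The system $\partial_tP=\nabla v$, $\partial_tv=\operatorname{div}W'(P)$ then has the uniformly convex entropy $\frac12|v|^2+W(P)$ near $\bar U=0$.

Its nonzero eigenvalues at $\bar U$ are $\pm c_1|\xi|$ and $\pm c_2|\xi|$. The eigenvectors are $(X\otimes\xi,-\omega X)$, with $X\parallel\xi$ and $X\perp\xi$ respectively. For the pressure wave,
$$2c_1\,\ell(P,v)=\alpha_1\operatorname{tr}P+\alpha_2P_{dd}.$$
So (H1) follows from $\alpha_1+\alpha_2\ne0$.

Take $\omega_\flat=c_2|\xi|$ and $X=P_\xi e_d$, and choose $\xi_*$ on the cone $c_2|\xi|=c_1\xi_d$. On this eigenvector $2c_1\ell=\alpha_2|X|^2\xi_d\ne0$. Since $c_2<c_1$, (H2) holds.

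If $d=3$, then $\operatorname{Ran}A(\xi)=\{(X\otimes\xi,v):X,v\in\mathbb R^3\}$, and (H3c) holds.

If $d=2$, then $\Gamma$ is a ray and the shear eigenvalue is simple. Its derivative along $h_*$ is a multiple of
$$W'''(0)(X\otimes\xi_*,X\otimes\xi_*,X\otimes\xi_*).$$
This vanishes, by the reflection that fixes $\xi_*$ and reverses $X$. Hence the left eigenvector annihilates $\sum_j\xi_{*j}D^2F^j(h_*,h_*)$, and the equation for $k$ in (H3b) is solvable. Also $2s-3<\sqrt{13}-3<8/13$.

Apply Theorem 5 with $r=s$. The data (6.2) have the form $(\nabla u_0,u_1)$ with $u_0$ compactly supported, so gluing proves Theorem 4. ∎

## 7. Proof of Theorem 2

The notation in this section is independent of Sections 2–5. The two light cones of (M) touch where $P_\xi D=0$, and the eigenprojections are singular there. The contact is quadratic. This lets us regularize the projections at the scale $|P_\xi D|\simeq\lambda^{-1/3}$, with errors no larger than those in Tataru's scalar argument.

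Let $\Delta_\lambda$ be a spatial Littlewood–Paley projection and $\tilde\Delta_\lambda$ an enlargement of it. We use Tataru's estimate [16], combined with Bernstein's inequality, in the following form.

*Let $\Box_g=\partial_t^2-g^{jk}\partial_j\partial_k$ on $[0,T]\times\mathbb R^3$, with $g$ bounded and uniformly positive. Assume $\|\nabla_{t,x}g\|_{L^1L^\infty}\lesssim1$ and $T\|\nabla_{t,x}^2g\|_{L^1L^\infty}\le k^2$, where $k\ge1$. Then for $2<p<\infty$,*
$$\|\tilde\Delta_\lambda v\|_{L^pL^\infty}\lesssim\lambda^{\frac12-\frac1p}\Big(k^{\frac1p}\|\nabla_{t,x}v\|_{L^\infty L^2}+k^{\frac1p-1}\|\Box_gv\|_{L^1L^2}\Big).\tag{7.1}$$

**Proposition 9.** *Let $s>13/6$ and $T\le1$. Let $U=(D,B)$ be a smooth divergence-free solution on $[0,T]$, and put $\beta(t)=\|\nabla U(t)\|_\infty$. If $\|U\|_{L^\infty H^s}\le M$ and $\|\beta\|_{L^1}\le1$, then $\|\beta\|_{L^2}\le C(M)$.*

*Proof.* Constants may depend on $M$. Fix a dyadic $\lambda\ge1$, and put $\nu=\lambda^{2/3}$ and $\theta=\lambda^{-1/3}$. Let $V$ be a smooth truncation of $D$ to spatial frequencies $\lesssim\nu$. Bernstein's inequality, the equation and the $H^2$ bound give
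$$\|D-V\|_\infty\lesssim\beta/\nu,\qquad\|\partial_t^j\partial_x^\alpha V\|_\infty\lesssim\nu^{j+|\alpha|-1}\min(\beta,\lambda^{1/3})\tag{7.2}$$
for $j\le2$ and $j+|\alpha|\ge1$.

Write $f\equiv f'$ if
$$\|(f-f')(t)\|_2\lesssim(1+\beta(t))\lambda^{4/3-s}.$$
Let $\partial$ be any first-order space or time derivative, and put $u=\lambda^{-1}\Delta_\lambda\partial D$. Then
$$\lambda\|u\|_2+\|\partial_tu\|_2\lesssim\lambda^{1-s}.$$

**Step 1: the localized equation.** We have
$$\partial_t^2\partial D+\operatorname{curl}\operatorname{curl}(\mathsf K(D)\partial D)=0 .$$
The standard commutator estimate [4, Lemma 2.100] gives
$$\|[\Delta_\lambda,\mathsf K(D)]\partial D\|_2\lesssim\beta\lambda^{-s}.$$
When $\partial=\partial_t$, we use here that $\partial_tD=\operatorname{curl}B$. Together with (7.2), this yields
$$\partial_t^2u+\operatorname{curl}\operatorname{curl}\tilde\Delta_\lambda(\mathsf K(V)u)\equiv0 .$$

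Commuting an entry of $\mathsf K(V)$ with an entry of $\operatorname{curl}\operatorname{curl}\tilde\Delta_\lambda$ costs $O(\lambda\beta)$ in operator norm. Since $\operatorname{div}u=0$, we get, in the left quantization,
$$\partial_t^2u+\operatorname{Op}(\chi\mathsf M)u\equiv0,\qquad\mathsf M=|\xi|^2(\psi I+2\psi'V_\perp\otimes V_\perp).\tag{7.3}$$
Here $V_\perp=P_\xi V$, and $\psi,\psi'$ are evaluated at $|V|^2$. The function $\chi=\chi(\xi/\lambda)$ is an annular cutoff equal to $1$ on the spectrum of $u$.

**Step 2: approximate diagonalization.** Define
$$g_o=\psi|\xi|^2,\qquad g_e=\psi|\xi|^2+2\psi'|V\times\xi|^2,\qquad\pi=\chi\,\frac{V_\perp\otimes V_\perp}{\theta^2+|V_\perp|^2}.$$
Both quadratic forms are uniformly positive. We have the exact identities
$$\pi\mathsf M=g_e\pi,\qquad(\chi-\pi)\mathsf M=g_o(\chi-\pi)+2\psi'\theta^2|\xi|^2\pi .\tag{7.4}$$

Let $\mathcal A$ be the class of symbols satisfying $|\partial_x^\alpha\partial_\xi^\gamma a|\lesssim\nu^{|\alpha|-|\gamma|}$ for all $\alpha,\gamma$. A dilation identifies $\mathcal A$ with $S^0_{0,0}$. We use two standard facts [8]. First, $\operatorname{Op}(\mathcal A)$ is bounded on $L^2$, by the Calderón–Vaillancourt theorem. Second, the first-order remainder formula for compositions gives
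$$\|\operatorname{Op}(a_1)\operatorname{Op}(a_2)-\operatorname{Op}(a_1a_2)\|_{L^2\to L^2}\lesssim C_1C_2$$
whenever $\partial_\xi a_1\in C_1\mathcal A$ and $\partial_xa_2\in C_2\mathcal A$.

The symbol $\pi$ is $\chi$ times a function of $V_\perp/\theta$ that is bounded with all its derivatives. Since $\theta\lambda=\nu$, (7.2) gives
$$\pi\in\mathcal A,\qquad\partial_\xi\pi\in\nu^{-1}\mathcal A,\qquad\nabla_{t,x}\pi\in\lambda^{1/3}\beta\mathcal A,\qquad\nabla^2_{t,x}\pi\in\lambda\beta\mathcal A .$$
Also $\partial_x(\chi\mathsf M)\in\lambda^2\beta\mathcal A$.

Put $v_e=\operatorname{Op}(\pi)u$ and $v_o=\operatorname{Op}(\chi-\pi)u$, so that $u=v_e+v_o$. Leibniz' rule gives
$$\Box_{g_e}v_e\equiv\operatorname{Op}(\pi)\partial_t^2u+\operatorname{Op}(g_e\pi)u .$$
By (7.3) and the composition estimate, with $C_1C_2=\lambda^{4/3}\beta$,
$$\operatorname{Op}(\pi)\partial_t^2u\equiv-\operatorname{Op}(\pi\mathsf M)u .$$
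So (7.4) yields $\Box_{g_e}v_e\equiv0$. The same argument gives
$$\Box_{g_o}v_o\equiv-\operatorname{Op}(2\psi'\theta^2|\xi|^2\pi)u\equiv0,$$
because $\theta^2\lambda^2=\lambda^{4/3}$.

**Step 3: summation.** Both $v_e$ and $v_o$ satisfy $\|\nabla_{t,x}v\|_2\lesssim\lambda^{1-s}$. By (7.2), estimate (7.1) applies to both metrics with $k=C\lambda^{1/3}$. Therefore
$$\|\Delta_\lambda\partial D\|_{L^pL^\infty}=\lambda\|\tilde\Delta_\lambda(v_e+v_o)\|_{L^pL^\infty}\lesssim\lambda^{\frac52-\frac2{3p}-s}.$$
The same bound holds for $\Delta_\lambda\nabla B$, since $\operatorname{curl}B=\partial_tD$ and $\operatorname{div}B=0$. As $p\downarrow2$, the exponent tends to $13/6-s<0$. Sum over $\lambda$, using Bernstein's inequality for the low frequencies. ∎

*Proof of Theorem 2.* The remaining argument is the frequency-envelope scheme used in [12, §6]. The symmetrizer $\operatorname{diag}(\mathsf K(D),I)$ gives the classical estimates
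$$\|U(t)\|_{H^\sigma}\le C\|U(0)\|_{H^\sigma}\quad(\sigma\ge0),\qquad\|(U-U')(t)\|_2\le C\|(U-U')(0)\|_2 .$$
Their constants depend on $\sigma$, on the sup norms of the solutions, and on the $L^1L^\infty$ norms of their gradients. The second estimate gives uniqueness.

For smooth data, bootstrap the bounds $\|\beta\|_{L^1}\le1$ and $\|U\|_\infty\le\|U_0\|_\infty+1$. They give an $H^s$ bound $M$ in terms of $\|U_0\|_{H^s}$. Proposition 9 and the equation then give
$$\|\beta\|_{L^1}+\|U-U_0\|_\infty\le C(M)T^{1/2}.$$
This closes the bootstrap for a time $T$ depending only on a bound for $\|U_0\|_{H^s}$.

For $U_0\in H^s$, let $U^j$ be the smooth solution whose data are $U_0$ truncated at frequency $2^j$. Let $(c_j)\in\ell^2$ be a slowly varying $H^s$ frequency envelope for $U_0$. Then
$$\|U^{j+1}-U^j\|_{L^\infty L^2}\lesssim2^{-js}c_j,\qquad\|U^j\|_{L^\infty H^{s+1}}\lesssim2^jc_j .$$
Hence $U^j$ converges in $C([0,T];H^s)$ to a solution $U$ with $\nabla U\in L^2L^\infty$, and
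$$\|U-U^j\|_{L^\infty H^s}^2\lesssim\sum_{i\ge j}c_i^2 .$$
The convergence is uniform on compact sets of data. Each map $U_0\mapsto U^j$ is continuous into $C([0,T];H^s)$, by interpolation. So $U_0\mapsto U$ is continuous. ∎

## References

1. L. Andersson, H. Zhang, *Well-posedness for rough solutions of the 3D compressible Euler equations*, arXiv:2208.10132.
2. X. An, H. Chen, S. Yin, *Low regularity ill-posedness for elastic waves driven by shock formation*, Amer. J. Math. 145 (2023); and *$H^{11/4}(\mathbb R^2)$ ill-posedness for 2D elastic wave system*, arXiv:2206.14012.
3. X. An, H. Chen, S. Yu, *Low-regularity local well-posedness for the elastic wave system*, arXiv:2411.15886.
4. H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
5. C. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, Springer, Chapter 5.
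6. M. Disconzi, C. Luo, G. Mazzone, J. Speck, *Rough sound waves in 3D compressible Euler flow with vorticity*, Selecta Math. 28 (2022).
7. P. Donnat, J.-L. Joly, G. Métivier, J. Rauch, *Diffractive nonlinear geometric optics*, Séminaire EDP, École Polytechnique, 1995–96.
8. H. Kumano-go, *Pseudo-Differential Operators*, MIT Press, 1981.
9. H. Lindblad, *Counterexamples to local existence for quasilinear wave equations*, Math. Res. Lett. 5 (1998).
10. G. Ohlmann, *Ill-posedness of a quasilinear wave equation in two dimensions for data in $H^{7/4}$*, arXiv:2107.03732.
11. R. Schippa, *Strichartz estimates for Maxwell equations in media: the partially anisotropic case*, arXiv:2108.07691.
12. R. Schippa, R. Schnaubelt, *On quasilinear Maxwell equations in two dimensions*, arXiv:2105.06146.
13. H. Smith, C. Sogge, *On Strichartz and eigenfunction estimates for low regularity metrics*, Math. Res. Lett. 1 (1994).
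14. H. Smith, D. Tataru, *Sharp counterexamples for Strichartz estimates for low regularity metrics*, Math. Res. Lett. 9 (2002).
15. H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).
16. D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002), 419–442.
17. Q. Wang, *Rough solutions of the 3-D compressible Euler equations*, Ann. of Math. 195 (2022); arXiv:1911.05038.
18. H. Zhang, *Improved local well-posedness in Sobolev spaces for two-dimensional compressible Euler equations*, arXiv:2512.08581.
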